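\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theoremAlph}{Theorem}
\renewcommand{\thetheoremAlph}{\Alph{theoremAlph}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\nb}{\mathbf n}
\newcommand{\qb}{\mathbf q}
\newcommand{\Qb}{\mathbf Q}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Scal}{\mathcal S}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\mm}{\mathfrak m}
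\newcommand{\e}{\varepsilon}
\newcommand{\lp}{\lessapprox}
\newcommand{\nm}[1]{\lVert #1\rVert}

\title[Pair correlation of quadratic polynomials]{Hecke Walks, Spectral Gaps, and the Pair Correlation of Quadratic Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the pair correlation of $\alpha j^2+\beta j$ modulo one, $1\le j\le N$, motivated by the Berry--Tabor conjecture for integrable quantum maps. We prove an asymptotic formula that is uniform in both coefficients. Unless the sequence is nearly linear or nearly periodic, its pair correlation is Poissonian up to the contribution of a single reflection $j\mapsto m-j$. This removes the averaging from a theorem of Marklof and Yesha. Under explicit Diophantine conditions, it also determines the sequences of Planck constants along which quantized quadratic twist maps have Poissonian pair correlation, and it gives a necessary and sufficient condition for a fixed polynomial.

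The proof has a loose parallel in the commuting random walk of Khalil and Luethi. After Poisson summation, our counting problem is stationary under a walk by diagonal Hecke elements. A spectral gap for this walk shows that any deviation from the Poisson law is mass escaping to the cusp.
\end{abstract}

\maketitle

\section{Introduction}

Given real numbers $x_1,\dots,x_N$, possibly depending on $N$, and $s>0$, let
\[
R_N(s)=\frac1N\#\Big\{1\le i\ne j\le N:\ \nm{x_i-x_j}\le \frac sN\Big\},
\]
where $\nm\cdot$ is the distance to $\Z$. The pair correlation is \textbf{Poissonian} if $R_N(s)\to 2s$ for every $s>0$, as it is for independent uniform points. Berry and Tabor \cite{BT} predicted Poisson statistics for the spectra of generic integrable systems. The simplest models are the quadratic sequences
\begin{equation}\label{eq:P}
x_j=P(j),\qquad P(x)=\alpha x^2+\beta x .
\end{equation}
Rudnick and Sarnak \cite{RS} proved that $\alpha j^2$ has Poissonian pair correlation for almost every $\alpha$. They also observed that some Diophantine condition is necessary.

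\begin{question}[cf.\ \cite{RS,MY}]\label{q:fixed}
Which quadratic polynomials have Poissonian pair correlation?
\end{question}

For quantum maps, the coefficients depend on the inverse Planck constant $N$. The quantization of the twist map with rotation number $2\kappa I+\nu$ at action $I\in[0,1]$ has eigenphases
\begin{equation}\label{eq:twist}
x_j=\frac{\kappa j^2}{N}+\nu j .
\end{equation}
Zelditch \cite{Zel} obtained the Poisson limit for almost every $(\kappa,\nu)$, either along a subsequence or after averaging over $N$. Marklof and Yesha \cite{MY} gave an explicit Diophantine condition on $\xi$ under which
\begin{equation}\label{eq:MY}
x_j=\frac{(j-\xi)^2}{2N}
\end{equation}
has Poissonian pair correlation, again on average over $N$.

\begin{question}[cf.\ \cite{Zel,MY}]\label{q:maps}
For explicit parameters, do \eqref{eq:twist} and \eqref{eq:MY} have Poissonian pair correlation without averaging? If not, along which sequences of $N$ do they?
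\end{question}

\subsection{Statement of the results}
We answer both questions, under explicit Diophantine conditions, by means of one estimate that is uniform in $\alpha$ and $\beta$.

\begin{definition}
Let $0<\eta<1$. The pair $(\alpha,\beta)\in\R^2$ is \textbf{$\eta$-admissible at $N$} if
\begin{enumerate}
\item[(A1)] no integer $1\le q\le N^{\eta}$ satisfies $\nm{q\alpha}\le N^{-3+\eta}$, and
\item[(A2)] no integer $1\le q\le N^{1+\eta}$ satisfies both $\nm{q\alpha}\le N^{-2+\eta}$ and $\nm{q\beta}\le N^{-1+\eta}$.
\end{enumerate}
\end{definition}

Condition (A1) excludes sequences that are nearly linear on progressions of small modulus. Condition (A2) excludes near periods, for which $P(j+q)$ is close to $P(j)$ for all $j\le N$. A third source of close pairs is an approximate symmetry $j\mapsto m-j$. Let $R_N^{(m)}(s)$ be the contribution to $R_N(s)$ of the pairs with $i+j=m$. Our main result says that there is no fourth source.

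\begin{theoremAlph}\label{thm:A}
There is an absolute constant $c>0$ with the following property. If $N\ge3$ and $(\alpha,\beta)$ is $\eta$-admissible at $N$, then the sequence \eqref{eq:P} satisfies
\[
R_N(s)=2s+\max_{m}R_N^{(m)}(s)+O_{\eta,s}\big((\log N)^{-c}\big)
\]
for every $s>0$. The implied constant does not depend on $\alpha$ or $\beta$.
\end{theoremAlph}

An irrational $\alpha$ has \textbf{finite type} if $\nm{q\alpha}\gg q^{-A}$ for some $A$. For a fixed polynomial we obtain the following criterion.

\begin{theoremAlph}\label{thm:B}
Let $\alpha$ have finite type. Suppose that for some $\delta>0$,
\begin{equation}\label{eq:hypB}
\max\{q^2\nm{q\alpha},\,q\nm{q\beta}\}\ge q^{\delta}\qquad\text{for all large } q .
\end{equation}
Then \eqref{eq:P} has Poissonian pair correlation if and only if, for every $k\ge1$,
\begin{equation}\label{eq:critB}
j^2\nm{P(j+k)-P(j)}\to\infty\qquad\text{as } j\to\infty .
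\end{equation}
In particular, it does so whenever $\alpha,\beta$ are real algebraic numbers and $\alpha$ is irrational.
\end{theoremAlph}

\begin{remark}
If the irrationality exponent of $\alpha$ is less than $3$, then \eqref{eq:hypB} holds for every $\beta$. The special case $\beta=0$ is the prediction of Rudnick and Sarnak for squares. Our concern here is with the linear term and with uniformity. For instance, \eqref{eq:hypB} allows irrationality exponents larger than $3$, for which $\alpha j^2$ itself does not have Poissonian pair correlation \cite{RS,HB}.
\end{remark}

\subsection{Quantum maps}
For \eqref{eq:MY}, no averaging is needed.

\begin{theoremAlph}\label{thm:C}
If $\xi$ has finite type, then \eqref{eq:MY} satisfies $R_N(s)=2s+O_{\xi,s}((\log N)^{-c})$.
\end{theoremAlph}

For twist maps, the answer depends on the tori with rational rotation number.

\begin{theoremAlph}\label{thm:D}
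Suppose that for some $\delta>0$ we have $\max\{\nm{q\kappa},\nm{q\nu}\}\ge q^{-1+\delta}$ for all large $q$. Then \eqref{eq:twist} has Poissonian pair correlation along an increasing sequence of integers $N$ if and only if, along this sequence,
\begin{equation}\label{eq:critD}
N\nm{NI-k/2}\to\infty
\end{equation}
for every $k\ge1$ and every $I\in(0,1)$ with $k(2\kappa I+\nu)\in\Z$. This holds along a sequence of density one, and it never holds along the sequence of all integers.
\end{theoremAlph}

The hypothesis holds for almost every $(\kappa,\nu)$. By \cite{Sch}, it also holds when $\kappa,\nu$ are algebraic and $1,\kappa,\nu$ are linearly independent over $\mathbb Q$.

\subsection{Limitations}
We save only a small power of $\log N$. We do not treat the borderline cases in which the factors $N^\eta$ in (A1) and (A2) are replaced by slowly growing functions. The method says nothing about higher correlations or polynomials of higher degree.

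\subsection{Related work}
For explicit $\alpha$, the closest published result we know is due to Heath-Brown \cite{HB}. For $\beta=0$ and $\nm{q\alpha}\gg q^{-5/4}$, he proved $R_N(s)=2s+O(s^{7/8})$ for $1\le s\le\log N$. His reduction to lattice points and short vectors is also our starting point. Truelsen \cite{Tr} derived the Poisson limit for $\beta=0$ from a conjecture on divisors in progressions. Correlations at scales longer than the mean spacing are treated in \cite{Hil}, and recent almost-everywhere results appear in \cite{LRT}. See \cite{Bor} for a recent account of the problem for explicit sequences.

Marklof and Str\"ombergsson \cite{MS} related pair correlation to the distribution of $M$ points of a Kronecker sequence on a closed horocycle of length $M^2$. For explicit $\alpha$, their method reaches length $M^{2-\e}$ under the Ramanujan conjecture. The extra term in Theorem~\ref{thm:A} is analogous to the contribution of exceptional subspaces in the work of Eskin, Margulis and Mozes \cite{EMM}.

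Several of our tools are borrowed. Moving a prime from one variable to another goes back to Daboussi and K\'atai \cite{Kat}. The use of the function $\Delta$ at a critical level of distribution is due to Hooley \cite{Hoo}. Lemma~\ref{lem:AP} follows Erd\H os \cite{Erd} and Shiu \cite{Shiu}. The moment recursion in Appendix~\ref{app} is that of Maier and Tenenbaum \cite{MT}; see also \cite{HT,KT}.

\subsection{Outline of the proof}
With $k=i-j$ and $m=i+j$, we must count the solutions of
\[
\nm{k(m\alpha+\beta)}\le s/N,\qquad k,m\ll N .
\]
For each $m$, this is a count of lattice points in a region of bounded area. Estimates for individual lattices therefore cannot give an asymptotic formula.

Our argument loosely resembles that of Khalil and Luethi \cite{KL}. They construct a random walk on an $S$-arithmetic space which commutes with the diagonal flow and leaves their measure stationary. They prove a spectral gap for the walk. They then compare their singular measure with a smooth one, at the cost of a ``mass term''.

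Because of the linear term, our count has no visible symmetry of this kind. Poisson summation reveals one. It produces a sum of the form
\[
\sum_{k,l\ll N,\ \nm{kl\alpha}\ll1/N}e(kl\beta),
\]
in which $\alpha$ and $\beta$ see only the product $n=kl$. In the notation of \cite[\S4]{KL}, the relevant lattices are $y_l=a(N^2,1)u(l\alpha,0)\Gamma_S$. The element $\gamma_p=a(p,p)$ commutes with the flow and satisfies $\gamma_py_l=y_{pl}$. On lattice vectors it acts by $(k,l)\mapsto(k/p,pl)$, and so it preserves the weight $e(kl\beta)$. Our walk assigns each prime factor of $n$ to $k$ or to $l$ at random. We only use Siegel transforms, so we only meet the continuous spectrum, where the averaging operator has the multiplier $\tau(n)^{-1}\sum_{k\mid n}k^{it}$. We can therefore work directly with divisors, and the $S$-arithmetic space will not appear again.

In Section~\ref{sec:gap} we prove a spectral gap for integers $n$ with almost twice the usual number of prime factors. In Section~\ref{sec:mass} we bound the mass term by a sieve, and we discard the remaining $n$. These two sections apply to all terms outside one line in the dual lattice. That line is handled by cancellation in Section~\ref{sec:line}.

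It follows in Section~\ref{sec:stat} that the dual sum barely changes when $k$ is divided by a small power $T$ of $\log N$ and $l$ is multiplied by $T$. In the original variables, the error in the Poisson law then equals $T$ times the number of lattice points in a region shrunk by the factor $T$. Section~\ref{sec:nondiv} shows that this escaping mass comes from a single $m$. The main results are deduced in Sections~\ref{sec:count} and~\ref{sec:proofs}.

\section{Preliminaries}

\subsection{Notational conventions}
We write $e(x)=e^{2\pi ix}$, $L=\log N$ and $L_2=\log\log N$. As usual, $\tau$ is the divisor function and $\Omega$ counts prime factors with multiplicity. An integer is $z$-smooth if it has no prime factor larger than $z$.

Until Section~\ref{sec:proofs}, we fix $0<\eta\le1/10$ and $C\ge3$, and we set $\rho=\eta/100$. We assume that $N$ is large in terms of $\eta$ and $C$, and that $(\alpha,\beta)$ is $\eta$-admissible at $N$. We put $\theta_m=m\alpha+\beta$, and $T$ denotes a parameter with $2\le T\le L$. Implied constants may depend on $\eta$ and $C$, while exponents written $O(1)$ are absolute. The notation $A\lp B$ means that $A\ll_\e L^\e B$ for every $\e>0$.

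\subsection{Quoted estimates}
Let $\Delta(n)=\max_v\#\{d\mid n:v<\log d\le v+1\}$. It satisfies $\Delta(n_1n_2)\le\tau(n_1)\Delta(n_2)$. Besides the estimates of Chebyshev and Mertens and the divisor bound, we use the following.
\begin{enumerate}
\item[(Q1)] \cite[Theorem 1]{KT} We have $\sum_{n\le x}\Delta(n)\ll x(\log\log x)^{11/4}$ for $x\ge100$.
\item[(Q2)] \cite[Theorem 3.6]{MV} Remove one residue class modulo each prime in a set $\mathcal P\subset[2,z]$. An interval of length $X\ge z^2$ retains $\ll X\prod_{p\in\mathcal P}(1-1/p)$ integers.
\item[(Q3)] \cite[Chapter 0]{HT} If $f$ is multiplicative and $0\le f\le1$, then $\sum_{n\le x}f(n)\ll x\exp\big(\sum_{p\le x}(f(p)-1)/p\big)$.
\item[(Q4)] \cite{Lan} For each $r$ there is $B$ such that $\tau(n)^2\ll_r\sum_{d\mid n,\,d\le n^{1/r}}\tau(d)^B$.
\item[(Q5)] \cite[Lemma 2.2]{Vau} If $X\ge1$, $(b,u_0)=1$ and $|\theta-b/u_0|\le u_0^{-2}$, then
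\[
\sum_{u\le\sqrt X}\min\{X/u,\nm{u\theta}^{-1}\}\ll(X/u_0+\sqrt X+u_0)\log(2Xu_0).
\]
\item[(Q6)] For $y\ge3$ and real $t\neq0$, the standard bounds for $\zeta$ give
\[
\exp\Big(\sum_{p\le y}\frac{\cos(t\log p)}p\Big)\asymp\Big|\zeta\Big(1+\frac1{\log y}+it\Big)\Big|\ll\frac1{|t|}+\log(2+|t|).
\]
\end{enumerate}

\subsection{Lattice points in convex sets}
Pick's formula gives the following dichotomy.
\begin{equation}\label{eq:pick}
\text{The integer points of a convex set $\mathcal C\subset\R^2$ are collinear, or number at most $6\,\mathrm{area}(\mathcal C)$.}
\end{equation}

\begin{lem}\label{lem:fibre}
Let $r$ be the number of $(k,b)\in\Z^2$ with $1\le k\le K$ and $|k\theta-b|\le\delta$. If $r>12K\delta$, then these pairs are $t(k_0,b_0)$, $1\le t\le r$, for a single pair $(k_0,b_0)$. In particular, $k_0\le K/r$ and $|k_0\theta-b_0|\le\delta/r$.
\end{lem}

\begin{proof}
Apply \eqref{eq:pick} to the parallelogram $0\le k\le K$, $|k\theta-b|\le\delta$. It contains the origin and has area $2K\delta$.
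\end{proof}

\begin{lem}\label{lem:one}
At most one integer $m$ with $|m|\le CN$ satisfies
\[
\#\{1\le k\le CN:\nm{k\theta_m}\le C/N\}\ge N^{1-\eta/4}.
\]
\end{lem}

\begin{proof}
Suppose $m>m'$ both do. Lemma~\ref{lem:fibre} gives $k,k'\ll N^{\eta/4}$ with $\nm{k\theta_m},\nm{k'\theta_{m'}}\ll N^{-2+\eta/4}$. Let $q'=kk'(m-m')\ll N^{1+\eta/2}$. Then
\[
q'\alpha=kk'(\theta_m-\theta_{m'}),\qquad q'\beta=q'\theta_m-mq'\alpha .
\]
Hence $\nm{q'\alpha}\ll N^{-2+\eta/2}$ and $\nm{q'\beta}\ll N^{-1+\eta/2}$, contrary to (A2).
\end{proof}

\subsection{The dual lattice}
For $\nb=(n,a)\in\Z^2$, let
\[
|\nb|=\max\{|n|/N^2,\ N|n\alpha-a|\}.
\]
The ball of radius $Y$ has area $4Y^2N$. Let $\qb=(q,a_0)$ be a shortest non-zero vector, and write $|\qb|=1/J$. It is primitive, and we may take $q\ge1$. Minkowski's theorem and (A1) give
\begin{equation}\label{eq:J}
N^{1/2}\le J\le N^{2-\eta},\qquad q\le N^2/J,\qquad |q\alpha-a_0|\le 1/(NJ).
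\end{equation}
We treat the line $\Z\qb$ separately, and so we define
\[
B(Y)=\{\nb\in\Z^2\setminus\Z\qb:\ |\nb|\le Y\}.
\]
By Dirichlet's theorem, there is $1\le q_1\le N^{1/4}$ with $\nm{q_1q\beta}\le N^{-1/4}$. Set $Q=q_1q$, $\Qb=q_1\qb$ and $M=\lfloor N^{1/10}\rfloor$. Then
\begin{equation}\label{eq:Q}
M|\Qb|\le N^{-3/20},\qquad M\nm{Q\beta}\le N^{-3/20}.
\end{equation}
Since $Q\le N^2$, we have $Q/\varphi(Q)\ll L_2$ and $\sum_{p\mid Q}1/p\ll\log L_2$.

\begin{lem}\label{lem:ball}
Let $Y>0$.
\begin{enumerate}
\item The set $B(Y)$ is empty unless $J\le2NY$, and $\#B(Y)\le12Y^2N$.
\item If $Y\ge N^{-1/20}$ and $d\mid Q$, then $\#\{\nb\in B(Y):d\mid n\}\ll Y^2N/d$.
\item For $X>0$, we have $\#\{\nb\in B(Y):|n|\le X\}\ll XY/N+YN^{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $B(Y)\neq\emptyset$, so that $YJ\ge1$. For $\nb\in B(Y)$, the integer
\[
r=na_0-aq=n(a_0-q\alpha)+q(n\alpha-a)
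\]
satisfies $0<|r|\le2NY/J$. The points with a given $r$ have the form $\nb_0+t\qb$, where $t$ runs over at most $2YJ+1\le3YJ$ consecutive integers. This proves (1).

If $d\mid n$, then $(d,q)\mid r$, and $t$ lies in one class modulo $d/(d,q)$. When $d\mid Q$, this modulus is at most $q_1\le YJ$. So there are $\ll NY/(J(d,q))$ values of $r$, each with $\ll YJ(d,q)/d$ points. This proves (2).

For (3), apply \eqref{eq:pick} to the set $|\nb|\le Y$, $|n|\le X$. If its integer points are collinear and not all in $\Z\qb$, they are multiples of a vector outside $\Z\qb$. By (1), that vector has norm at least $J/(2N)\ge N^{-1/2}/2$.
\end{proof}

\subsection{Poisson summation}
Let $f$ be a Schwartz function on $\R^2$ and $\hat f(\xi,\zeta)=\iint f(y,t)e(-\xi y-\zeta t)\,dy\,dt$. For $k\in\N$, $\gamma\in\R$ and $X,\delta>0$, Poisson summation gives
\begin{equation}\label{eq:poisson}
\sum_{m,b\in\Z}f\Big(\frac mX,\frac{k(m\alpha+\gamma)-b}{\delta}\Big)
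=X\delta\sum_{l,a\in\Z}e(kl\gamma)\,\hat f\big(X(a-kl\alpha),\delta l\big).
\end{equation}
We fix an even Schwartz function $\omega\ge0$ on $\R$ with $\omega\ge1$ on $[-1,1]$ and $\hat\omega$ supported in $[-1,1]$.

\section{Spectral Gap of the Hecke Walk}\label{sec:gap}

In this section we show that, for integers with many prime factors, the logarithms of the divisors are almost invariant under translation by $\log T$.

Define $z$, $\lambda$ and $y$ by
\[
\log z=\frac{L\sqrt{\log L_2}}{L_2},\qquad \lambda=\frac{\log\log z}{200},\qquad \log\log y=40\lambda .
\]
Thus $\log z=L^{1+o(1)}$ and $\log y=(\log z)^{1/5}$. For $1\le i\le200$, let
\[
\Pi_i=\{p:(i-1)\lambda<\log\log p\le i\lambda\},\qquad h_i=\sum_{p\in\Pi_i}\frac1p=\lambda+O(1).
\]
An integer is \textbf{rich} if it has at least $1.9\lambda$ prime factors in each $\Pi_i$, counted with multiplicity.

Let $\Wcal$ be the set of $C^2$ functions $w:\R\to\mathbb C$ that are supported in an interval of length $2L_2$ and satisfy $|w|,|w'|,|w''|\le1$. Put
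\[
\Dcal(n)=\sup_{w\in\Wcal}\Big|\sum_{k\mid n}\big(w(\log k)-w(\log k+\log T)\big)\Big| .
\]
Then $\Dcal\le2\tau$. Since $\Wcal$ is invariant under translation,
\begin{equation}\label{eq:Dmult}
\Dcal(n_1n_2)\le\tau(n_1)\Dcal(n_2)\qquad\text{if }(n_1,n_2)=1 .
\end{equation}

\begin{prop}\label{prop:gap}
The sum of $\Dcal(d)/d$ over all rich $z$-smooth integers $d$ is $O((\log z)^{0.99})$.
\end{prop}

\begin{proof}
Write $d=d_1d_2$, where $d_1$ is $y$-smooth and all prime factors of $d_2$ exceed $y$. The primes of $d_1$ provide cancellation on average over the position of $w$. The primes of $d_2$ provide that average.

\medskip\noindent\textbf{Step 1} (Separating the two ranges). Let
\[
\tau(d_1,t)=\sum_{k\mid d_1}k^{it},\qquad \Ecal(d_1)=\int_\R|\tau(d_1,t)|^2\,\frac{\min\{1,t^2\}}{1+t^2}\,dt .
\]
For $w\in\Wcal$, put $G(v)=\sum_{k\mid d_1}\big(w(v+\log k)-w(v+\log k+\log T)\big)$. The sum in the definition of $\Dcal(d)$ is $\sum_{k\mid d_2}G(\log k)$. Its modulus is at most
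\[
\Delta(d_2)\sum_{j\in\Z}\sup_{[j,j+1]}|G|\le\Delta(d_2)\int_\R(|G|+|G'|).
\]
The function $G$ is supported in an interval of length $\log d_1+3L_2$. Moreover,
\[
\Big|\int G(v)e^{-itv}dv\Big|=\Big|(1-T^{it})\,\tau(d_1,t)\int w(v)e^{-itv}dv\Big|\ll L_2^2\,\frac{\min\{1,|t|\}}{1+t^2}\,|\tau(d_1,t)| .
\]
Cauchy--Schwarz and Plancherel's theorem give
\begin{equation}\label{eq:sep}
\Dcal(d)\lp\Delta(d_2)\big(\Ecal(d_1)\log 3d_1\big)^{1/2}.
\end{equation}

\medskip\noindent\textbf{Step 2} (Small primes). If $d$ is rich, then $\Omega(d_1)\ge1.9\log\log y$. Let $\sum'$ denote a sum over such $y$-smooth $d_1$. We have $|1+p^{it}|^2/2=1+\cos(t\log p)$. Rankin's trick and (Q6) therefore give
\begin{align*}
\sideset{}{'}\sum\frac{|\tau(d_1,t)|^2}{\tau(d_1)d_1}
&\le(\log y)^{-1.9\log(3/2)}\prod_{p\le y}\Big(1+\frac32\cdot\frac{1+\cos(t\log p)}p+O(p^{-2})\Big)\\
&\ll(\log y)^{0.73}\Big(\frac1{|t|}+\log(2+|t|)\Big)^{3/2}.
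\end{align*}
Integrating in $t$, we get $\sum'\Ecal(d_1)/(\tau(d_1)d_1)\ll(\log y)^{0.73}$. We also have $\sum'\tau(d_1)\log(3d_1)/d_1\ll(\log y)^3$. By Cauchy--Schwarz,
\begin{equation}\label{eq:small}
\sideset{}{'}\sum\frac{(\Ecal(d_1)\log3d_1)^{1/2}}{d_1}\ll(\log y)^{1.87}.
\end{equation}

\medskip\noindent\textbf{Step 3} (Large primes). Let $\sum''$ run over the $d_2$ composed of primes in $(y,z]$ that have at least $1.9\lambda$ prime factors in each of $\Pi_{41},\dots,\Pi_{200}$. We claim that
\begin{equation}\label{eq:large}
\sideset{}{''}\sum\frac{\Delta(d_2)}{d_2}\lp\frac{(\log z)^{1.01}}{(\log y)^2}.
\end{equation}
Since $\Delta\le\tau$, the non-squarefree $d_2$ contribute $\ll(\log z)^2/y$, which is negligible.

Fix integers $R_i\ge1.9\lambda$ for $41\le i\le200$, and let $R=\sum R_i$. Choose $R$ primes independently, $R_i$ of them from $\Pi_i$ with probabilities $1/(h_ip)$. Let $\widetilde\Delta$ be the largest number of subset sums of their logarithms in an interval $(v,v+1]$. The squarefree $d_2$ with exactly $R_i$ prime factors in each $\Pi_i$ contribute at most
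\[
\E\widetilde\Delta\cdot\prod_i h_i^{R_i}/R_i!\,.
\]

List the random primes block by block, starting from $\Pi_{200}$. Keep the first $r=\lfloor\log\log z/\log2\rfloor$ of them. This is possible because $R\ge1.52\log\log z>r$. If the $t$-th prime belongs to $\Pi_i$, then $t>1.9\lambda(200-i)$. By Chebyshev's bound, $\lfloor\log p\rfloor$ takes any given value with probability
\[
\ll e^{-(i-1)\lambda}\le\frac{e^{\lambda+t/1.9}}{\log z}\le 2e^\lambda\,2^{-(r+1-t)} .
\]
We apply Lemma~\ref{lem:subset} to these $r$ integer parts, in reverse order, with $K\ll e^\lambda=(\log z)^{0.005}$ and $w=200$. Taking integer parts costs a factor $r+1$, and the other primes cost $2^{R-r}$. Thus
\[
\E\widetilde\Delta\ll2^{R-r}\,r^2\,2^{r/200}e^\lambda\lp2^R(\log z)^{-0.99}.
\]
The sum over all $(R_i)$ of $\prod_i(2h_i)^{R_i}/R_i!$ is at most $\exp(2\sum h_i)\ll(\log z/\log y)^2$. This proves \eqref{eq:large}.

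By \eqref{eq:sep}, \eqref{eq:small} and \eqref{eq:large}, the sum in the proposition is $\lp(\log z)^{1.01}(\log y)^{-0.13}=(\log z)^{0.984}$.
\end{proof}

\section{The Mass Term}\label{sec:mass}

We now compare the small prime factors of $n$, for $(n,a)\in B(Y)$, with those of a random integer. The loss is smaller than any power of $L$.

Write $n=n^\flat n^\sharp$, where $n^\flat$ is the largest $z$-smooth divisor of $n$. For a function $f$ with $0\le f\le2\tau$, let
\[
\mm(f)=\frac1L+\frac1{\log z}\sum_{d\le N,\ d\ z\text{-smooth}}\frac{f(d)}d .
\]
By (Q1) and partial summation, $\mm(\Delta)\lp1$.

\begin{lem}\label{lem:AP}
Let $n_0$ and $1\le Q'\le N^2$ be coprime integers. Let $n$ run over those $n_0+tQ'$, $1\le t\le M$, that lie in $[1,N^3]$. Then $\sum_n\tau(n^\sharp)f(n^\flat)\lp M\mm(f)$.
\end{lem}

\begin{proof}
Let $D=N^{1/40}$. We have $\tau(n^\sharp)\le2^{3L/\log z}\lp1$. For $d\le D$, (Q2) shows that $\ll ML_2/(d\log z)$ terms have $n^\flat=d$. This handles the terms with $n^\flat\le D$.

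Each remaining term has a $z$-smooth divisor in $(D,Dz]$, and $Dz\le M$. Put $\sigma=\log L_2/\log z$. For $p\le z$, convexity gives $p^\sigma\le1+L_2\log p/\log z$. The number of remaining terms is therefore
\[
\ll M\sum_{d>D,\ d\ z\text{-smooth}}\frac1d\le MD^{-\sigma}\prod_{p\le z}(1-p^{\sigma-1})^{-1}\ll M\exp\Big(-\frac{L_2\sqrt{\log L_2}}{40}+O(L_2)\Big).
\]
This is $\ll_BML^{-B}$ for every $B$. By (Q4) with $r=120$, we have $\sum_n\tau(n)^2\ll ML^{O(1)}$. By Cauchy--Schwarz, the remaining terms contribute $\ll M/L$.
\end{proof}

For the rest of this section, sums over $\nb=(n,a)$ of a function of $n$ are restricted to $n\ge1$, unless that function is $\tau((n,Q))$ or its square. Let $N^{-1/20}\le Y\le N^{1/20}$. For $\Scal\subset B(Y)$, define
\[
\Scal^+=\{\nb-t\Qb:\nb\in\Scal,\ 1\le t\le M\},\qquad \sigma(\Scal)=\frac{\#\Scal^+}{Y^2N}.
\]
By \eqref{eq:Q}, $\Scal^+\subset B(2Y)$, and so $\sigma(\Scal)\ll1$. By \eqref{eq:Q} and Lemma~\ref{lem:ball}(3),
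\begin{equation}\label{eq:strip}
\sigma(\Scal)\ll V^{-1}+N^{-1/10}\qquad\text{if }|n|\le YN^2/V\text{ on }\Scal .
\end{equation}

\begin{prop}\label{prop:mass}
Suppose that $F\ge0$ satisfies $F(gn)\le\tau(g)\tau(n^\sharp)f(n^\flat)$ for all $g\mid Q$ and $n\geq1$. Then
\[
\sum_{\nb\in\Scal}F(n)\lp\mm(f)\,\sigma(\Scal)^{1/2}\,Y^2N .
\]
\end{prop}

\begin{proof}
Each $\nb\in\Scal$ can be written in $M$ ways as $\nb_0+t\Qb$ with $\nb_0\in\Scal^+$ and $1\le t\le M$. Fix $\nb_0$ and let $g=(n_0,Q)$. The integers $(n_0+tQ)/g$ form a progression to which Lemma~\ref{lem:AP} applies. Hence
\[
\sum_{\nb\in\Scal}F(n)\lp\mm(f)\sum_{\nb_0\in\Scal^+}\tau((n_0,Q)).
\]
By Lemma~\ref{lem:ball}(2),
\[
\sum_{\nb_0\in B(2Y)}\tau((n_0,Q))^2\ll Y^2N\sum_{d\mid Q}\frac{\tau(d)^2}d\ll Y^2NL_2^4 .
\]
Cauchy--Schwarz completes the proof.
\end{proof}

\begin{corollary}\label{cor:pairs}
If $KK'\le YN^2$, then the number of $(k,l,a)$ with $1\le k\le K$, $1\le l\le K'$ and $(kl,a)\in\Scal$ is $\lp\sigma(\Scal)^{1/4}Y^2N$.
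\end{corollary}

\begin{proof}
Each $n$ has at most $\Delta(n)(2+\log(YN^2/n))$ such factorizations. Proposition~\ref{prop:mass} applies with $F=f=\Delta$. Using it on the dyadic ranges $n\asymp YN^2/V$, together with \eqref{eq:strip}, gives
\[
\sum_{\nb\in B(Y)}\Delta(n)\big(2+\log(YN^2/n)\big)^2\lp Y^2N .
\]
It also gives $\sum_{\nb\in\Scal}\Delta(n)\lp\sigma(\Scal)^{1/2}Y^2N$. Now apply Cauchy--Schwarz.
\end{proof}

Let $d^\circ$ be the largest divisor of $d$ that is coprime to $Q$. We call $n$ \textbf{good} if $(n^\flat)^\circ$ is rich.

\begin{corollary}\label{cor:good}
We have $\sum_{\nb\in B(Y),\ n\text{ good}}\Dcal(n)\lp Y^2NL^{-1/100}$.
\end{corollary}

\begin{proof}
Let $F=\Dcal\cdot\mathbf 1_{\mathrm{good}}$. Let $f(d)=\tau(d/d^\circ)\Dcal(d^\circ)$ if $d^\circ$ is rich, and $f(d)=0$ otherwise. The hypothesis of Proposition~\ref{prop:mass} follows from \eqref{eq:Dmult}. By Proposition~\ref{prop:gap},
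\[
\mm(f)\ll L^{-1}+(Q/\varphi(Q))^2(\log z)^{-0.01}\lp L^{-1/100}.\qedhere
\]
\end{proof}

The sieve alone cannot discard the integers that are not good. For these, we use the fact that each value of one factor rarely has many partners.

\begin{lem}\label{lem:bad}
Let $1\le U\le N^{1/100}$. The number of $(k,l,a)$ such that
\[
1\le k,l\le UN,\qquad |kl\alpha-a|\le U/N,\qquad (kl,a)\notin\Z\qb,\qquad kl\text{ is not good}
\]
is $\ll U^3NL^{-10^{-6}}$.
\end{lem}

\begin{proof}
Let $\Omega_i(l)$ count, with multiplicity, the prime factors of $l$ that lie in $\Pi_i$ and do not divide $Q$. Call $l$ \emph{deficient} if $\Omega_i(l)<0.95\lambda$ for some $i$. If $kl$ is not good, then $k$ or $l$ is deficient. By symmetry, we may assume that $l$ is.

We have $\sum_{p\in\Pi_i,\,p\nmid Q}1/p=(1+o(1))\lambda$ and $0.05+0.95\log0.95>0.00127$. Applying (Q3) to $0.95^{\Omega_i}$, we find that the number of deficient $l\le UN$ is
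\[
\ll UNe^{-0.00125\lambda}\ll UNL^{-6\cdot10^{-6}}.
\]

For each $l$, let $r(l)$ be the number of $(k,a)$ that satisfy the first three conditions of the lemma. Put $R_0=12U^2L^{3\cdot10^{-6}}$. The deficient $l$ with $r(l)\le R_0$ contribute $\ll U^3NL^{-3\cdot10^{-6}}$.

Now suppose $R<r(l)\le2R$, where $R=2^jR_0$. By Lemma~\ref{lem:fibre}, all the pairs $(k,a)$ are multiples of one pair $(k_0,a')$ with $k_0\le UN/R$ and $|k_0l\alpha-a'|\le U/(NR)$. Since $r(l)>0$, we have $(k_0l,a')\notin\Z\qb$. Thus $(k_0l,a')\in B(Y)$ with $Y=U^2/R\le1$.

If $Y\ge N^{-1/20}$, Corollary~\ref{cor:pairs} shows that there are $\lp Y^2N$ such $l$. They contribute $\lp RY^2N=U^4N/R$. If $Y<N^{-1/20}$, Lemma~\ref{lem:ball}(1) and the divisor bound show that they contribute $\ll RY^2N^{1+1/100}\le U^2N^{1-1/25}$. There are $O(L)$ values of $R$, and summing over them proves the lemma.
\end{proof}

\section{The Shortest Vector}\label{sec:line}

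The line $\Z\qb$ may contain far more than $N$ points of the unit ball. We bound its contribution using the oscillation of $e(n\beta)$. Note that $(kl,a)\in\Z\qb$ exactly when $q\mid kl$ and $a=kla_0/q$. In that case, $|(kl,a)|=kl/(qJ)$.

\begin{lem}\label{lem:line}
Let $F:\N^2\to\mathbb C$ be supported on $kl\le qJN^\rho$. Suppose that its supremum, and its total variation in each variable, are at most $N^\rho$. Then, for $1\le h\le N^\rho$,
\[
\sum_{q\mid kl}e(hkl\beta)F(k,l)\ll N^{1-\eta/4}.
\]
\end{lem}

\begin{proof}
We split according to $d=(k,q)$ and use M\"obius inversion. The sum becomes
\[
\sum_{df\mid q}\mu(f)\sum_{k',l'}e(k'l'\theta)\,F(dfk',ql'/d),\qquad\theta=hfq\beta .
\]
Here $k'l'\le X:=JN^\rho/f$. Fix $d$ and $f$ with $X\ge1$. We fix the smaller of $k',l'$ and sum by parts over the larger. The inner sum is then
\[
\ll N^\rho\sum_{u\le\sqrt X}\min\{X/u,\nm{u\theta}^{-1}\}.
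\]

Dirichlet's theorem gives coprime $b$ and $u_0\le N^{1-\eta/2}$ with $|u_0\theta-b|\le N^{-1+\eta/2}$. Suppose that $X/u_0>N^{1-\eta/2}$. Then $u_0hf\le JN^{-1+\eta}$. By \eqref{eq:J}, the integer $u_0hfq$ violates (A2).

Thus $X/u_0\le N^{1-\eta/2}$. By \eqref{eq:J}, we also have $\sqrt X\le N^{1-\eta/2+\rho}$. So (Q5) bounds the inner sum by $O(N^{1-\eta/2+2\rho}L)$. There are $O(N^\rho)$ pairs $(d,f)$.
\end{proof}

This yields our basic upper bound. Let
\[
\Ncal(K,X,\delta;\gamma)=\#\{(k,m,b)\in\Z^3:1\le k\le K,\ |m|\le X,\ |k(m\alpha+\gamma)-b|\le\delta\}.
\]

\begin{lem}\label{lem:upper}
Let $1\le H\le L$ be an integer. Put $Y=1/H$ and $X=CHN$, and suppose that $K\geq1$ and $K/\delta\le YN^2$, where $0<\delta<1$. Then
\[
\frac1H\sum_{h=1}^H\Ncal(K,X,\delta;h\beta)\ll X\delta\Big(K+N^{1-\eta/4}+\sum\min\Big\{1,\frac1{H\nm{kl\beta}}\Big\}\Big).
\]
The last sum is over $(k,l,a)$ with $1\le k\le K$, $1\le l\le1/\delta$ and $(kl,a)\in B(Y)$.
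\end{lem}

\begin{proof}
We majorize using $f=\omega\otimes\omega$ and apply \eqref{eq:poisson}. The terms with $l=0$ contribute $O(X\delta K)$. The terms $(l,a)$ and $(-l,-a)$ are conjugate, so it suffices to consider $l\ge1$. The non-zero terms then have $l\le1/\delta$ and $|(kl,a)|\le Y$.

On $\Z\qb$, we apply Lemma~\ref{lem:line} for each $h$. Its hypothesis holds because the weight $\hat\omega(X(a-kl\alpha))\hat\omega(\delta l)$, with $a=kla_0/q$, has bounded derivatives with respect to $\log k$ and $\log l$. For the other terms, we sum the geometric series in $h$.
\end{proof}

\section{Stationarity}\label{sec:stat}

We now compare the counting problem with a contracted copy of itself.

A \textbf{test function} is a smooth $\Phi:\R^3\to[0,1]$ which is supported in $[1/T,C]\times[-C,C]^2$ and whose derivatives of each order $j$ are $O_j(T^j)$. For $V\in\{1,T\}$, define
\[
S_V(m)=V\sum_{k\ge1,\ b\in\Z}\Phi\Big(\frac{Vk}N,\frac mN,VN(k\theta_m-b)\Big),\qquad S_V=\sum_{m\in\Z}S_V(m).
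\]

\begin{prop}\label{prop:stat}
There is an absolute constant $A\ge1$ such that every test function satisfies
\[
S_1-N\int\Phi=S_T+O\big(N/T+T^ANL^{-10^{-6}}\big).
\]
\end{prop}

\begin{proof}
Let $\widetilde\Phi(x,\xi,\zeta)$ be the Fourier transform of $\Phi$ in its last two variables. By \eqref{eq:poisson},
\[
S_V=\sum_{k\ge1}\sum_{l,a\in\Z}e(kl\beta)\,\widetilde\Phi\Big(\frac{Vk}N,N(a-kl\alpha),\frac l{VN}\Big).
\]
The terms with $l=0$ give $(N/V)\int\Phi+O(T)$. For $\nb=(n,a)$ with $n\ge1$, put
\[
w_\nb(v)=\widetilde\Phi\big(e^v/N,\ N(a-n\alpha),\ ne^{-v}/N\big).
\]
The terms with $l\ne0$ give $2\operatorname{Re}Z_V$, where
\[
Z_V=\sum_{\nb:\,n\ge1}e(n\beta)\sum_{k\mid n}w_\nb(\log k+\log V).
\]
It suffices to show that $Z_1-Z_T\ll T^{O(1)}NL^{-10^{-6}}$.

The function $w_\nb$ is supported where $1/T\le e^v/N\le C$, an interval of length at most $2L_2$. On this interval, $ne^{-v}/N\ge n/(CN^2)$. The rapid decay of $\widetilde\Phi$ therefore gives
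\begin{equation}\label{eq:decay}
|w_\nb|+|w_\nb'|+|w_\nb''|\ll_BT^{O_B(1)}(1+|\nb|)^{-B}\qquad\text{for every }B .
\end{equation}
Taking $B$ large in terms of $\eta$, we may discard the terms with $|\nb|>N^\rho$ at a cost of $O(1)$.

On $\Z\qb$, the weight has derivatives $\ll T^{O(1)}$ with respect to $\log k$ and $\log l$. By Lemma~\ref{lem:line}, this line contributes $O(N^{1-\eta/4})$ to each $Z_V$.

We split the remaining $\nb$ into $B(1)$ and the shells $B(Y)\setminus B(Y/2)$, with $Y=2,4,\dots$ and $Y\le2N^\rho$. On each piece we use \eqref{eq:decay} with $B=4$. Then $w_\nb$ is a multiple of an element of $\Wcal$ by a factor $\ll T^{O(1)}Y^{-4}$. By Corollary~\ref{cor:good}, the good $n$ contribute
\[
\lp T^{O(1)}Y^{-2}NL^{-1/100}
\]
to $Z_1-Z_T$.

For the other $n$, we bound $Z_1$ and $Z_T$ separately. Every non-zero term has $N/T^2\le k\le CN$, and hence $l=n/k\le YT^2N$. Lemma~\ref{lem:bad} with $U=CYT^2$ shows that these terms contribute
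\[
\ll T^{O(1)}Y^{-1}NL^{-10^{-6}}.
\]
Summing over $Y$ completes the proof.
\end{proof}

For a single $m$, the two counts agree for an elementary reason.

\begin{lem}\label{lem:single}
For every $m$, we have $S_T(m)=S_1(m)+O(T^2)$.
\end{lem}

\begin{proof}
Both sums involve only pairs with $1\le k\le CN$ and $|k\theta_m-b|\le C/N$. If there are at most $12C^2$ such pairs, both sums are $O(T)$. Otherwise, Lemma~\ref{lem:fibre} shows that the pairs are multiples of one pair $(k_0,b_0)$. Then
\[
S_V(m)=V\sum_{t\ge1}f(Vt),\qquad f(t)=\Phi\big(tk_0/N,\ m/N,\ tN(k_0\theta_m-b_0)\big).
\]
The total variation of $f$ is $O(T)$. Hence $S_V(m)=\int_0^\infty f+O(VT)$.
\end{proof}

\section{Non-divergence}\label{sec:nondiv}

The trivial size of $S_T$ is $N$, up to small factors. We show that only one value of $m$ can make a contribution of this size.

\begin{prop}\label{prop:nondiv}
There is an integer $m_0$ such that
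\begin{equation}\label{eq:nondiv}
\#\Big\{(k,m,b):1\le k\le\frac{CN}T,\ |m|\le CN,\ m\ne m_0,\ |k\theta_m-b|\le\frac C{TN}\Big\}\lp\frac N{T^{1+1/32}} .
\end{equation}
\end{prop}

\begin{proof}
Let $H=\lfloor T^{1/4}\rfloor$ and $K=CN/T$. A \emph{resonance} is a pair of integers $(h,m')$ with
\[
1\le h\le H,\qquad|m'|\le HN,\qquad\nm{h\beta+m'\alpha}\le H/N^2 .
\]

\medskip\noindent\textbf{Case 1} (There is a resonance). By \eqref{eq:J}, we have
\[
hq\le HN^2/J,\qquad\nm{hq\alpha}\le H/(NJ),\qquad\nm{hq\beta}\le q\nm{h\beta+m'\alpha}+|m'|\nm{q\alpha}\le2H/J .
\]
So (A2) forces $J\le N^{1-\eta/2}$.

Let $m_0=m'/h$ if this is an integer, and choose $m_0$ arbitrarily otherwise. For a triple counted in \eqref{eq:nondiv}, put $l=|hm-m'|$. Then $1\le l\le2CHN$ and
\[
\nm{kl\alpha}\le h\nm{k\theta_m}+k\nm{h\beta+m'\alpha}\le\frac{2CH}{TN}.
\]
Thus $|(kl,a)|\le Y:=2C^2H/T$ for some $a$. Each pair $(k,l)$ comes from at most two triples.

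By Corollary~\ref{cor:pairs}, there are $\lp Y^2N\ll NT^{-3/2}$ pairs with $(kl,a)\notin\Z\qb$. The ball contains $O(J)$ points of $\Z\qb$. By the divisor bound, they account for $O(N^{1-\eta/4})$ pairs. This proves \eqref{eq:nondiv} in Case~1.

\medskip\noindent\textbf{Case 2} (There is no resonance). We bound the count with no $m$ removed. Put $X=CHN$, $\delta=CH/(TN)$ and $Y=1/H$. For each $h\le H$, the map $(k,m,b)\mapsto(k,hm,hb)$ shows that the count is at most $\Ncal(K,X,\delta;h\beta)$. We have $K/\delta=YN^2$. By Lemma~\ref{lem:upper}, the count is
\begin{equation}\label{eq:case2}
\ll\frac{H^2}T\Big(\frac NT+N^{1-\eta/4}+\Sigma\Big),
\end{equation}
where $\Sigma$ is the last sum in that lemma.

Let $\e=H^{-1/2}$ and $\Scal=\{\nb\in B(Y):\nm{n\beta}\le\e\}$. Outside $\Scal$, each term of $\Sigma$ is at most $H^{-1/2}$. Corollary~\ref{cor:pairs} gives
\begin{equation}\label{eq:Sigma}
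\Sigma\lp\big(H^{-1/2}+\sigma(\Scal)^{1/4}\big)Y^2N .
\end{equation}

We claim that $\sigma(\Scal)\ll\e$. We may assume $B(Y)\neq\emptyset$, so that $J\le2NY$. By \eqref{eq:Q}, the points of $\Scal^+$ satisfy $|\nb|\le2Y$ and $\nm{n\beta}\le2\e$. Poisson summation on $\Z^3$ gives
\begin{align*}
\#\Scal^+&\le\sum_{n,a,b}\omega\Big(\frac n{2YN^2}\Big)\,\omega\Big(\frac{N(n\alpha-a)}{2Y}\Big)\,\omega\Big(\frac{n\beta-b}{2\e}\Big)\\
&=8\e Y^2N\sum_{j,m',h}\hat\omega\big(2YN^2(h\beta+m'\alpha-j)\big)\,\hat\omega\Big(\frac{2Ym'}N\Big)\,\hat\omega(2\e h).
\end{align*}
A non-zero term with $h\ne0$ would give a resonance, after changing signs if necessary. A non-zero term with $h=0$ has $|(m',j)|\le1/(2YN)\le1/J$. Since $1/J$ is the length of a shortest vector, there are at most nine such terms. This proves the claim.

Now \eqref{eq:Sigma} gives $\Sigma\lp H^{-2-1/8}N$. So \eqref{eq:case2} is $\lp NT^{-3/2}+NT^{-1}H^{-1/8}$, as required.
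\end{proof}

\section{The Counting Theorem}\label{sec:count}

We combine the last two sections and remove the smoothing.

\begin{theorem}\label{thm:count}
There is an absolute constant $c>0$ with the following property. If $(\alpha,\beta)$ is $\eta$-admissible at $N$, then there is an integer $m_0$ such that, for every convex set $\mathcal C\subset[0,C-1]\times[1-C,C-1]^2$,
\[
\#\Big\{(k,m,b)\in\N\times\Z^2:m\ne m_0,\ \Big(\frac kN,\frac mN,N(k\theta_m-b)\Big)\in\mathcal C\Big\}=N\,\mathrm{vol}(\mathcal C)+O_{\eta,C}(NL^{-c}).
\]
\end{theorem}

\begin{proof}
Let $A$ be as in Proposition~\ref{prop:stat}. Put $c_0=10^{-6}/(A+1)$ and $T=L^{c_0}$, and take $m_0$ from Proposition~\ref{prop:nondiv}. For any test function, that proposition gives $S_T-S_T(m_0)\lp NT^{-1/32}$. By Proposition~\ref{prop:stat} and Lemma~\ref{lem:single},
\begin{equation}\label{eq:smooth}
\Big|\sum_{m\ne m_0}S_1(m)-N\int\Phi\Big|\lp NT^{-1/32}.
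\end{equation}

Since $\mathcal C$ is convex, mollification gives test functions $\Phi^\pm$ with $\int\Phi^\pm=\mathrm{vol}(\mathcal C)+O(1/T)$. We can arrange that $\Phi^-\le\mathbf 1_{\mathcal C}$ everywhere, and that $\mathbf 1_{\mathcal C}\le\Phi^+$ where the first coordinate is at least $2/T$.

It remains to count the triples with $k\le2N/T$. We apply Lemma~\ref{lem:upper} with $H=1$, $K=2N/T$ and $\delta=C/N$. Its last sum involves only $kl\le2N^2/T$. By Corollary~\ref{cor:pairs} and \eqref{eq:strip},
\[
\Ncal(2N/T,CN,C/N;\beta)\lp NT^{-1/4}.
\]
The theorem now follows from \eqref{eq:smooth}, with $c=c_0/33$.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:A}}
Admissibility is preserved when $\eta$ decreases. So we may assume that $\eta\le1/10$, and also that $N$ is large. Let $C=3+s$. With $k=i-j$ and $m=i+j$, we have $P(i)-P(j)=k\theta_m$ and
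\begin{equation}\label{eq:Rm}
\frac N2R_N^{(m)}(s)=\#\{k\equiv m\bmod 2:\ 1\le k<m,\ k+m\le2N,\ \nm{k\theta_m}\le s/N\}.
\end{equation}
By Lemma~\ref{lem:one}, there is an integer $m_*$ with the following property. For every other $m\in[0,2N]$, at most $N^{1-\eta/4}$ integers $k\le2N$ satisfy $\nm{k\theta_m}\le s/N$. In particular,
\[
R_N^{(m_*)}(s)=\max_mR_N^{(m)}(s)+O(N^{-\eta/4}).
\]

To sum \eqref{eq:Rm} over $m\ne m_*$, we use
\[
\mathbf 1_{k\equiv m\bmod2}=1-\mathbf 1_{2\mid k}-\mathbf 1_{2\mid m}+2\cdot\mathbf 1_{2\mid k}\mathbf 1_{2\mid m}.
\]
In each of the four terms, write $k=e_1k'$ and $m=e_2m'$ with $e_1,e_2\in\{1,2\}$. Then $k\theta_m=k'(m'e_1e_2\alpha+e_1\beta)$. The pair $(e_1e_2\alpha,e_1\beta)$ is $\eta/2$-admissible at $N$: if $q$ violated this, then $e_1e_2q$ would violate (A1) or (A2) for $(\alpha,\beta)$. We apply Theorem~\ref{thm:count} to this pair and to the convex set
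\[
\{(x,y,t):0<e_1x<e_2y,\ e_1x+e_2y\le2,\ |t|\le s\},
\]
which has volume $2s/(e_1e_2)$.

The theorem omits the fibre $m'=m_0$, while we wish to omit $e_2m'=m_*$. Suppose these differ. The first contains at most $N^{1-\eta/4}$ points, by the choice of $m_*$. The second contains $O(NL^{-c})$ points, by Theorem~\ref{thm:count} applied to a planar section. Hence
\[
R_N(s)-R_N^{(m_*)}(s)=2\cdot2s\Big(1-\frac12-\frac12+\frac24\Big)+O(L^{-c})=2s+O(L^{-c}).\qed
\]

\subsection{A criterion}
We next determine when the extra term in Theorem~\ref{thm:A} tends to zero.

\begin{corollary}\label{cor:crit}
Fix $\eta$, and let $N$ run over an increasing sequence. Suppose that $(\alpha,\beta)$, which may depend on $N$, is $\eta$-admissible at each large $N$. Then \eqref{eq:P} has Poissonian pair correlation along the sequence if and only if, for all $k\ge1$ and $0<\e<1$,
\begin{equation}\label{eq:crit}
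N^2\min\{\nm{k\theta_m}:\ m\equiv k\bmod2,\ \e N\le m\le(2-\e)N\}\to\infty .
\end{equation}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:A}, the pair correlation is Poissonian exactly when $\max_mR_N^{(m)}(s)\to0$ for every $s$.

Suppose that, for infinitely many $N$, the count in \eqref{eq:Rm} is at least $\e N$ for some $m$. Then $\e N\le m\le(2-\e)N$. By Lemma~\ref{lem:fibre}, every counted $k$ is a multiple of some $k_0\le1/\e$ with $\nm{k_0\theta_m}\le s/(\e N^2)$. If $m$ is odd, then so is $k_0$. Thus $k_0$ or $2k_0$ has the parity of $m$, and \eqref{eq:crit} fails for some fixed $k$.

Conversely, suppose that $\nm{k\theta_m}\le s/N^2$ for infinitely many $N$, with $k,\e,s$ fixed and $m$ as in \eqref{eq:crit}. Every odd multiple of $k$ below $\e N$ is then counted in \eqref{eq:Rm}. So $R_N^{(m)}(s)\ge\e/k-o(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
Since $\alpha$ has finite type, (A1) holds for small $\eta$ and all large $N$. Suppose that $q$ violates (A2). Then $q\to\infty$ as $N\to\infty$, because $\alpha$ is irrational. Using $N\ge q^{1/(1+\eta)}$, we get $q^2\nm{q\alpha}\le q^{3\eta}$ and $q\nm{q\beta}\le q^{2\eta}$. This contradicts \eqref{eq:hypB} if $3\eta<\delta$. So Corollary~\ref{cor:crit} applies. Writing $m=2j+k$, we see that \eqref{eq:crit} is equivalent to \eqref{eq:critB}.

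Now let $\alpha,\beta$ be algebraic, with $\alpha$ irrational. Roth's theorem gives finite type and \eqref{eq:hypB}. If $\beta\in\mathbb Q+\mathbb Q\alpha$, it also gives $\nm{km\alpha+k\beta}\gg_km^{-3/2}$ for large $m$. Otherwise, the same bound follows from Schmidt's theorem \cite{Sch}. That theorem states that $|q_1q_2|^{1+\e}\nm{q_1\alpha+q_2\beta}<1$ has only finitely many solutions in non-zero integers, for each $\e>0$. In both cases, \eqref{eq:critB} holds. \qed

\subsection{Proof of Theorem~\ref{thm:C}}
Up to an additive constant, \eqref{eq:MY} is \eqref{eq:P} with $\alpha=1/(2N)$ and $\beta=-\xi/N$. Choose $\eta$ so small that, for large $N$,
\begin{equation}\label{eq:xi}
\nm{2t\xi}>N^{-1/2}\qquad(1\le t\le N^\eta).
\end{equation}
We may assume $\eta\le1/10$. Condition (A1) is clear. If $q$ violates (A2), then $q=2Nt$ with $t\le N^\eta$. In that case $\nm{q\beta}=\nm{2t\xi}$, which contradicts \eqref{eq:xi}.

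Since $2N\theta_m=m-2\xi$, we have $\nm{k\theta_m}\ge\nm{2k\xi}/(2N)$. If the count in \eqref{eq:Rm} were at least $N^{1-\eta}$, then Lemma~\ref{lem:fibre} would give $k_0\le N^\eta$ with $\nm{2k_0\xi}\le2sN^{-1+\eta}$. This again contradicts \eqref{eq:xi}. So $\max_mR_N^{(m)}(s)\le2N^{-\eta}$, and Theorem~\ref{thm:A} completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:D}}
Here $\alpha=\kappa/N$ and $\beta=\nu$. By Dirichlet's theorem, the hypothesis implies that $1,\kappa,\nu$ are linearly independent over $\mathbb Q$. In particular, $\kappa\ne0$, so (A1) holds for small $\eta$ and large $N$. If $q$ violates (A2), then $|q\kappa-Nt|\le N^{-1+\eta}$ for some integer $t\neq0$. So $q\gg N$, and
\[
\max\{\nm{q\kappa},\nm{q\nu}\}\le N^{-1+\eta}\le q^{-1+2\eta}.
\]
This is impossible for large $N$ if $2\eta<\delta$. Hence Corollary~\ref{cor:crit} applies.

Suppose that \eqref{eq:crit} fails for some $k$ and $\e$. Along a subsequence, there is then a fixed integer $t$ with
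\[
k(m\kappa/N+\nu)=t+O(N^{-2}),\qquad m\equiv k\bmod 2,\qquad \e N\le m\le(2-\e)N .
\]
Define $I$ by $k(2\kappa I+\nu)=t$. The first relation says that $m=2NI+O(1/N)$. Hence $I\in(0,1)$, and $N\nm{NI-k/2}$ stays bounded. The same computation in reverse shows that the failure of \eqref{eq:critD} implies the failure of \eqref{eq:crit}. This proves the criterion.

There are countably many pairs $(k,I)$ in \eqref{eq:critD}, and each $I$ is irrational. For fixed $(k,I)$ and $B$, the set of $N$ with $N\nm{NI-k/2}\le B$ therefore has density zero. A diagonal argument gives a sequence of density one along which \eqref{eq:critD} holds for every pair. Finally, some pair $(k,I)$ has $k$ even, and Dirichlet's theorem gives infinitely many $N$ with $N\nm{NI}\le1$. So \eqref{eq:critD} fails along the full sequence. \qed

\appendix
\section{Concentration of Random Subset Sums}\label{app}

We prove the lemma used in Step~3 of Proposition~\ref{prop:gap}.

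\begin{lem}\label{lem:subset}
Let $K\ge1$, and let $X_1,\dots,X_r$ be independent integer-valued random variables with $\mathbb P(X_i=x)\le K2^{-i}$ for all $i$ and $x$. Then, for every integer $w\ge1$,
\[
\E\max_x\#\Big\{I\subset\{1,\dots,r\}:\sum_{i\in I}X_i=x\Big\}\ll_w2^{r/w}Kr .
\]
\end{lem}

\begin{proof}
Let $D_i(x)$ be the number of subsets of $\{1,\dots,i\}$ with sum $x$, and let $M_w(i)=\sum_xD_i(x)^w$. Then $M_1(i)=2^i$ and
\[
D_i(x)=D_{i-1}(x)+D_{i-1}(x-X_i).
\]
Expanding the $w$-th power and averaging over $X_i$ gives
\[
\E[M_w(i)\mid X_1,\dots,X_{i-1}]\le2M_w(i-1)+K2^{-i}\sum_{0<v<w}\binom wvM_v(i-1)M_{w-v}(i-1).
\]
By H\"older's inequality, $M_vM_{w-v}\le M_1M_{w-1}$. So the quantities $\mu_w(i)=2^{-i}\E M_w(i)$ satisfy
\[
\mu_w(i)\le\mu_w(i-1)+2^{w-2}K\mu_{w-1}(i-1)\qquad(w\ge2).
\]
Also $\mu_1(i)=\mu_w(0)=1$. By induction on $w$, we get $\mu_w(i)\ll_w(Kr)^{w-1}$ for $i\le r$. The lemma follows, since $\E\max_xD_r(x)\le(2^r\mu_w(r))^{1/w}$.
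\end{proof}

\begin{thebibliography}{EMM05}

\bibitem[BT77]{BT} M.~V. Berry and M. Tabor, \emph{Level clustering in the regular spectrum}, Proc. Roy. Soc. London Ser. A \textbf{356} (1977), 375--394.

\bibitem[Bor26]{Bor} B. Borda, \emph{Poissonian pair correlations of random subsequences of $\{n\alpha\}$}, arXiv:2612.05438.

\bibitem[Erd52]{Erd} P. Erd\H os, \emph{On the sum $\sum_{k=1}^xd(f(k))$}, J. London Math. Soc. \textbf{27} (1952), 7--15.

\bibitem[EMM05]{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular $2$-tori}, Ann. of Math. \textbf{161} (2005), 679--725.

\bibitem[HT88]{HT} R.~R. Hall and G. Tenenbaum, \emph{Divisors}, Cambridge University Press, 1988.

\bibitem[HB10]{HB} D.~R. Heath-Brown, \emph{Pair correlation for fractional parts of $\alpha n^2$}, Math. Proc. Cambridge Philos. Soc. \textbf{148} (2010), 385--407.

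\bibitem[Hil22]{Hil} T. Hille, \emph{On the $\sigma$-pair correlation density of quadratic sequences modulo one}, arXiv:2203.06266.

\bibitem[Hoo79]{Hoo} C. Hooley, \emph{On a new technique and its applications to the theory of numbers}, Proc. London Math. Soc. \textbf{38} (1979), 115--151.

\bibitem[K\'at86]{Kat} I. K\'atai, \emph{A remark on a theorem of H.~Daboussi}, Acta Math. Hungar. \textbf{47} (1986), 223--225.

\bibitem[KL23]{KL} O. Khalil and M. Luethi, \emph{Random walks, spectral gaps, and Khintchine's theorem on fractals}, Invent. Math. \textbf{232} (2023), 713--831.

\bibitem[KT23]{KT} D. Koukoulopoulos and T. Tao, \emph{An upper bound on the mean value of the Erd\H os--Hooley Delta function}, Proc. Lond. Math. Soc. \textbf{127} (2023), 1865--1885.

\bibitem[Lan89]{Lan} B. Landreau, \emph{A new proof of a theorem of van der Corput}, Bull. London Math. Soc. \textbf{21} (1989), 366--368.

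\bibitem[LRT26]{LRT} C. Lutsko, N. Rome and N. Technau, \emph{Poissonian correlations of $\alpha n^d$ mod $1$}, arXiv:2605.06974.

\bibitem[MT85]{MT} H. Maier and G. Tenenbaum, \emph{On the normal concentration of divisors}, J. London Math. Soc. \textbf{31} (1985), 393--400.

\bibitem[MS03]{MS} J. Marklof and A. Str\"ombergsson, \emph{Equidistribution of Kronecker sequences along closed horocycles}, Geom. Funct. Anal. \textbf{13} (2003), 1239--1280.

\bibitem[MY18]{MY} J. Marklof and N. Yesha, \emph{Pair correlation for quadratic polynomials mod $1$}, Compos. Math. \textbf{154} (2018), 960--983.

\bibitem[MV07]{MV} H.~L. Montgomery and R.~C. Vaughan, \emph{Multiplicative Number Theory I}, Cambridge University Press, 2007.

\bibitem[RS98]{RS} Z. Rudnick and P. Sarnak, \emph{The pair correlation function of fractional parts of polynomials}, Comm. Math. Phys. \textbf{194} (1998), 61--70.

\bibitem[Sch70]{Sch} W.~M. Schmidt, \emph{Simultaneous approximation to algebraic numbers by rationals}, Acta Math. \textbf{125} (1970), 189--201.

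\bibitem[Shi80]{Shiu} P. Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. \textbf{313} (1980), 161--170.

\bibitem[Tru10]{Tr} J.~L. Truelsen, \emph{Divisor problems and the pair correlation for the fractional parts of $n^2\alpha$}, Int. Math. Res. Not. (2010), 3144--3183.

\bibitem[Vau97]{Vau} R.~C. Vaughan, \emph{The Hardy--Littlewood Method}, 2nd ed., Cambridge University Press, 1997.

\bibitem[Zel98]{Zel} S. Zelditch, \emph{Level spacings for integrable quantum maps in genus zero}, Comm. Math. Phys. \textbf{196} (1998), 289--318; Addendum, 319--329.

\end{thebibliography}

\end{document}
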